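\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Exa}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}

\def\IN{\mathbb N}\def\IR{\mathbb R}\def\IC{\mathbb C}\def\IZ{\mathbb Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\bY{\mathbf Y}\def\ox{\otimes}\def\eps{\varepsilon}\def\La{\Lambda}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Cliff}{Cliff}
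\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Property (T) and the strong Baum--Connes conjecture]{Property (T) is the only obstruction to the strong Baum--Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the countable groups for which the Dirac--dual Dirac method proves the Baum--Connes conjecture. A group $G$ has a $\gamma$-element equal to $1$ if and only if no infinite subgroup of $G$ maps densely into a connected Lie group, possibly trivial, in such a way that the translation action has property (T). In particular, a group without non-abelian free subgroups either contains an infinite Kazhdan group or satisfies the Baum--Connes conjecture with coefficients. As applications, we show that the condition $\gamma=1$ is invariant under measure equivalence, and that it holds for every countable group of $C^2$-diffeomorphisms of the circle. We also prove that a group which contains expanders, or whose assembly map fails to be injective for some coefficients, has an infinite Kazhdan subgroup with no infinite exact quotient.
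\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Baum--Connes conjecture with coefficients \cite{BCH} predicts that, for a countable group $G$ and a $G$-$C^*$-algebra $A$, the assembly map
\[ \mu_A: K_*^{\mathrm{top}}(G;A)\to K_*(A\rtimes_r G) \]
is an isomorphism. Most of the known cases come from Kasparov's Dirac--dual Dirac method \cite{Kas}. We say that $G$ satisfies the \emph{strong Baum--Connes conjecture}, or that $\gamma=1$ for $G$, if there are a separable proper $G$-$C^*$-algebra $\cP$ and classes $\beta\in KK^G(\IC,\cP)$ and $\alpha\in KK^G(\cP,\IC)$ with $\beta\ox_\cP\alpha=1$. In that case the assembly map is an isomorphism for all coefficients, for the reduced and for the maximal crossed product \cite{GHT,HK}.

Two lines of work have marked out the range of this method. On the positive side, N.~Higson and G.~Kasparov \cite{HK} proved $\gamma=1$ for a-T-menable groups, and J.-L.~Tu \cite{Tu} extended their theorem to groupoids. Further groups are reached through actions on trees and other permanence properties \cite{Pim,CE,MN}. Through the coarse groupoid \cite{STY} and its equivariant version, introduced by L.~Guo \cite{Guo}, Tu's theorem also applies to the equivariant coarse assembly map. That map is bijective if the space has an equivariant coarse embedding into Hilbert space, and injective if it has any coarse embedding \cite{Guo}. Each of these results starts from a geometric structure that has to be supplied in advance.

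On the negative side, $\gamma=1$ implies $K$-amenability in the sense of J.~Cuntz \cite{Cun}, and this fails for any group with an infinite Kazhdan subgroup. Expanders give what appears to be a second obstruction. Groups containing them violate the conjecture with coefficients \cite{HLS}. Counterexamples to injectivity and to surjectivity without coefficients have recently been announced \cite{OAIa,OAIb}.

This paper closes the gap between the two sides. Up to a connected Lie group, Kazhdan subgroups are the only obstruction.

\begin{Def}\label{def:over}
A countable group $H$ is \emph{Kazhdan over} a connected Lie group $Q$ if there is a homomorphism $H\to Q$ with dense image such that the translation action of $H$ on $Q$, with Haar measure, has property (T) in the sense of Zimmer \cite{Zim}.
\end{Def}

For $Q=\{1\}$, this is Kazhdan's property (T) for $H$. Nontrivial groups $Q$ cannot be avoided in the following theorem; see Example~\ref{exa:lattice}.

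\begin{Thm}[Section~\ref{sec:proof}]\label{thm:main}
For a countable group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ satisfies the strong Baum--Connes conjecture.
\item $G$ is $K$-amenable.
\item No infinite subgroup of $G$ is Kazhdan over a connected Lie group.
\item Every ergodic nonsingular action of $G$ with property (T) is isomorphic to the action on $G/F$ for a finite subgroup $F$.
\end{enumerate}
In particular, every group satisfying \textup{(3)} satisfies the Baum--Connes conjecture with coefficients.
\end{Thm}

The main content is the implication from (3) to (1). It assumes no exactness, no coarse embedding and no finiteness condition. Its proof has three parts. Call a nonsingular $G$-space \emph{rigid} if almost equivariant maps from it to Hilbert space representations are close to equivariant ones. First, we show that the part of an ergodic rigid space that is seen by representations is induced from a homogeneous space of a locally compact group (Theorem~\ref{thm:structure}). Under (3), all ergodic rigid spaces are therefore proper. Second, a minimax argument turns this absence of rigid spaces into a nonlinear change of coordinates on a representation of $G$, after which the action on Hilbert space is proper (Proposition~\ref{pro:wandering}). Third, we carry the Bott periodicity of \cite{HKT,HK} along this change of coordinates (Theorem~\ref{thm:factor}).

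Condition (3) can often be checked directly.

\begin{Cor}[Section~\ref{sec:permanence}]\label{cor:permanence}
\leavevmode
\begin{enumerate}
\item[(a)] A countable group with no non-abelian free subgroup satisfies the strong Baum--Connes conjecture if and only if it has no infinite Kazhdan subgroup.
\item[(b)] The strong Baum--Connes conjecture holds for a countable group if each of its infinite finitely generated subgroups has an action with unbounded orbits on a $\mathrm{CAT}(0)$ cube complex.
\item[(c)] The strong Baum--Connes conjecture is invariant under measure equivalence.
\item[(d)] The strong Baum--Connes conjecture is preserved by arbitrary group extensions.
\end{enumerate}
\end{Cor}

As a second application, we treat groups of circle diffeomorphisms. For diffeomorphism groups, injectivity of the assembly map has been proved under discreteness assumptions; see \cite{DT} and the references there. Using a cocycle of A.~Navas \cite{Nav}, we obtain bijectivity on the circle with no such assumption.

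\begin{Thm}[Section~\ref{sec:circle}]\label{thm:circle}
Let $r>3/2$. Every countable group of $C^{r}$-diffeomorphisms of the circle satisfies the strong Baum--Connes conjecture, and hence the Baum--Connes conjecture with coefficients.
\end{Thm}

Finally, a relative version of the argument shows that expanders are not an independent obstruction.

\begin{Thm}[Section~\ref{sec:injectivity}]\label{thm:injectivity}
Let $G$ be a countable group in which every infinite Kazhdan subgroup has an infinite exact quotient. Then $\mu_A$ is split injective for every separable $A$, and $G$ does not weakly contain expanders.
\end{Thm}

Thus every countable group that weakly contains expanders, however it is constructed, has an infinite subgroup with property (T). Our results do not decide whether the assembly map of a Kazhdan group is bijective. It can be, as V.~Lafforgue's theorem on hyperbolic groups \cite{Laf} shows.

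\smallskip
\noindent\textbf{Organization of the paper.} Section 2 introduces rigid actions and their elementary properties. Section 3 proves the structure theorem. Section 4 constructs the proper algebra, shows that rigid actions obstruct $K$-amenability, and proves Theorem~\ref{thm:main}. Section 5 contains the applications.

\section{Preliminaries on rigid actions}

Throughout, $G$ is a countable discrete group. A \emph{representation} is an orthogonal representation on a separable real Hilbert space; unitary representations are regarded as such. A \emph{measured $G$-space} is a standard Borel $G$-space $Y$ with a quasi-invariant probability measure $\nu$. Maps on $Y$ are measurable, and identities between them hold almost everywhere. Locally compact groups are second countable, and their homogeneous spaces carry the Haar measure class.

\subsection{Rigid $G$-spaces}

For a representation $(\pi,\cH)$, let $E(\pi)\subseteq L^2(Y;\cH)$ be the space of equivariant maps, and let $\Pi_\pi$ be the orthogonal projection onto it. Fix numbers $a_g>0$ with $\sum_{g\in G}a_g=1$. Then $E(\pi)$ is the kernel of the bounded quadratic form
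\[ \|\nabla\xi\|^2=\sum_{g\in G}a_g\int_Y|\pi(g)\xi(y)-\xi(gy)|^2\,\min\Big\{1,\frac{d(g^{-1}\nu)}{d\nu}(y)\Big\}\,d\nu(y). \]

\begin{Def}\label{def:rigid}
Let $(\pi_n,\cH_n)$ be representations. A uniformly bounded sequence of maps $\xi_n:Y\to\cH_n$ is \emph{almost equivariant} if $\pi_n(g)\xi_n(y)-\xi_n(gy)\to0$ in measure for every $g\in G$. The space $Y$ is \emph{rigid} if for every such sequence there are equivariant maps $\zeta_n:Y\to\cH_n$ with $\xi_n-\zeta_n\to0$ in measure.

An ergodic action has \emph{property (T)} if the same holds with the representations $\pi_n$ replaced by arbitrary cocycles $G\times Y\to O(\cH_n)$.
\end{Def}

The last condition is one of the usual equivalent forms of Zimmer's definition; see \cite{AD} and \cite[Section 3]{PV}. Both notions depend only on the measure class. A uniformly bounded sequence is almost equivariant exactly when $\|\nabla\xi_n\|\to0$. Radial retraction onto a ball preserves equivariance, so rigidity says that $\|\xi_n-\Pi_{\pi_n}\xi_n\|_2\to0$ for all such sequences.

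We call an ergodic $Y$ \emph{proper} if it is isomorphic to $G/F$ with $F$ finite. This is equivalent to $E(\ell^2(G))\ne0$. Indeed, for a countable $G$-set $I$, a nonzero equivariant map $\xi:Y\to\ell^2(I)$ gives an equivariant map
\begin{equation}\label{eq:argmax}
y\longmapsto\{i\in I:\ |\xi(y)(i)|\text{ is maximal}\}
\end{equation}
to the countable set of nonempty finite subsets of $I$.

Let $\cU$ be the direct sum of $\ell^2(G)$ and of a dense sequence in the space of representations of $G$ on $\ell^2(\IN)$, with the topology of pointwise strong convergence.

\begin{Lem}\label{lem:universal}
If the condition defining rigidity holds whenever all $\pi_n$ equal $\cU$, then $Y$ is rigid.
\end{Lem}

\begin{proof}
The hypothesis says that for each $\eps>0$ there is $\eta>0$ with the following property. If $|\xi|\le1$ and $\|\nabla\xi\|<\eta$, then $\|\xi-\zeta\|_2\le\eps$ for some equivariant $\zeta$ with $|\zeta|\le1$. This property passes to subrepresentations with the same $\eta$.

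It also passes to limits. Suppose that $\pi_j\to\pi$ and that $\|\nabla\xi\|<\eta$ for $\pi$. The same inequality holds for $\pi_j$ when $j$ is large, which gives $\pi_j$-equivariant maps $\zeta_j$. A weak-$*$ cluster point of $(\zeta_j)$ in $L^\infty(Y;\cH)$ is $\pi$-equivariant and lies within $\eps$ of $\xi$. Every representation is contained in a limit of subrepresentations of $\cU$, so one $\eta$ works for all of them.
\end{proof}

\begin{Lem}\label{lem:components}
If $Y$ is rigid, then almost every ergodic component of $Y$ is rigid. If almost every ergodic component is proper, then there is an equivariant map $Y\to\Prob(G)$.
\end{Lem}

\begin{proof}
Let $\nu=\int\nu_z\,dz$ be the ergodic decomposition, in which the $\nu_z$ have the same Radon--Nikodym cocycle as $\nu$ \cite{GS}. The form $\|\nabla\xi\|^2$ is the direct integral of the forms of the components, so $\Pi_\cU=\int^\oplus\Pi_z\,dz$. Choose a sequence $(\xi_j)$ of simple maps into the unit ball of $\cU$ which, for every $z$, is $L^2(\nu_z)$-dense among all maps into that ball.

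Suppose that the first claim fails. By Lemma~\ref{lem:universal}, there are $\eps>0$ and a set of $z$ of positive measure such that, for each $n$, some $j$ satisfies
\[ \|\nabla\xi_j\|_z<1/n\qquad\text{and}\qquad\|\xi_j-\Pi_z\xi_j\|_z>\eps. \]
The least such $j$ depends measurably on $z$. Using the corresponding $\xi_j$ on these components, and $0$ on the others, gives a sequence that contradicts the rigidity of $Y$.

For the second claim, replace $\cU$ by $\ell^2(G)$. On each component take the first nonzero $\Pi_z\xi_j$, normalize it, and square its coordinates.
\end{proof}

\begin{Lem}\label{lem:induction}
Let $\La\le G$ and let $Y_0$ be a measured $\La$-space. Then $Y_0$ is rigid if and only if the induced $G$-space $G\times_\La Y_0$ is rigid. If $Y_0$ has property (T), so does $G\times_\La Y_0$.
\end{Lem}

\begin{proof}
Suppose that $Y_0$ is rigid. Restrict an almost equivariant sequence to $Y_0$, approximate it there by $\La$-equivariant maps, and extend these $G$-equivariantly. The extensions approximate the sequence on every translate of $Y_0$. The same argument applies to cocycles.

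Conversely, fix a transversal for $G/\La$ containing $1$. A map $\xi:Y_0\to\cH_\pi$ extends to a map into $\operatorname{Ind}_\La^G\pi=\bigoplus_t t\cH_\pi$ by $ty\mapsto t\xi(y)$. This extension preserves equivariance and almost equivariance. Given $G$-equivariant approximations of the extended maps, restrict them to $Y_0$ and project to $\cH_\pi$.
\end{proof}

\subsection{Translation actions}

Let $\rho:\La\to L$ be a homomorphism with dense image from a countable group to a locally compact group. The translation action of $\La$ on $L$ is ergodic.

\begin{Lem}\label{lem:translation}
For a compact subgroup $K\le L$, the following are equivalent: the $\La$-space $L/K$ is rigid; the $\La$-space $L$ is rigid; the action of $\La$ on $L$ has property (T).
\end{Lem}

\begin{proof}
Property (T) implies rigidity. Rigidity passes from $L$ to $L/K$ by averaging over right translations by $K$.

Suppose that $L/K$ is rigid. Let $\sigma_n:\La\times L\to O(\cH_n)$ be cocycles, and let $\xi_n:L\to\cH_n$ be almost equivariant for them. Let $\La$ act on $L^2(L;\cH_n)$, formed with left Haar measure, by $(g\varphi)(gl)=\sigma_n(g,l)\varphi(l)$. Choose a compact neighborhood $U$ of $1$ with $KU=U$. The maps
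\[ \Xi_n:L/K\to L^2(L;\cH_n),\qquad \Xi_n(qK)=1_{qU}\,\xi_n, \]
are almost equivariant. Let $\Xi_n'$ be uniformly bounded equivariant maps with $\Xi_n-\Xi'_n\to0$ in measure, and put
\[ \zeta_n(l)=\frac1{|U^{-1}|}\int_{lU^{-1}}\Xi'_n(qK)(l)\,dq. \]
Then $\zeta_n$ is equivariant for $\sigma_n$. For compact $C\subseteq L$ we have
\[ \int_C|\zeta_n-\xi_n|^2\,dl\le\frac1{|U^{-1}|}\int_{CU^{-1}}\|\Xi_n'(qK)-\Xi_n(qK)\|^2\,dq\longrightarrow0.\qedhere \]
\end{proof}

\begin{Exa}\label{exa:lattice}
Let $H$ be a torsion-free irreducible lattice in $SO_0(3,2)\times SO_0(4,1)$, for instance one coming from the form $x_1^2+x_2^2+x_3^2+\sqrt2x_4^2-x_5^2$ over $\IZ[\sqrt2]$. Since $SO_0(3,2)$ has property (T), so does the action of $H$ on $SO_0(4,1)$ \cite[Section 3]{PV}. Thus $H$ is Kazhdan over $SO_0(4,1)$. However, $H$ has no infinite Kazhdan subgroup. Such a subgroup would fix a point of hyperbolic $4$-space and hence embed in $SO(4)$, whose countable subgroups are a-T-menable \cite{GHW}.
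\end{Exa}

\subsection{A technical lemma}

The following facts replace the usual consequences of property (T). Recall that $L$ is \emph{almost connected} if its group of components is compact. Open subgroups of such a group have finite index.

\begin{Lem}\label{lem:technical}
Let $\rho:\La\to L$ have dense image, with $L$ almost connected, and suppose that the $\La$-space $L$ is rigid.
\begin{enumerate}
\item Every equivariant map from $L$ to a countable $\La$-set takes its values in a finite orbit.
\item The group $\La$ is finitely generated.
\item For every isometric action of $\La$ on a separable affine Hilbert space $\cA$, there is a continuous equivariant map $L\to\cA$.
\item No finite index subgroup of $\La$ has an infinite a-T-menable quotient.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By ergodicity the values lie in one orbit. Let $C$ be a fiber of positive measure. There is an open symmetric neighborhood $U$ of $1$ such that $lC\cap C$ has positive measure for all $l\in U$. So $\rho^{-1}(U)$ fixes the corresponding value. By density, $\rho^{-1}(U)$ generates the preimage of the open subgroup generated by $U$, and this preimage has finite index.

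(2) Write $\La$ as an increasing union of finitely generated subgroups $\La_n$. The representations $\ell^2(\La/\La_n)$ contain an almost invariant sequence of unit vectors. By rigidity, $E(\ell^2(\La/\La_n))\ne0$ for some $n$. By \eqref{eq:argmax} and (1), $\La_n$ has finite index.

(3) For $t>0$, Schoenberg's theorem gives a representation $\cH_t$ and an equivariant map $e_t:\cA\to\cH_t$ with total range such that $\langle e_t(a),e_t(a')\rangle=\exp(-t|a-a'|^2)$. The constant maps $e_t(a_0)$ are almost equivariant as $t\to0$. Hence there is a nonzero $\zeta\in E(\cH_t)$ for some $t$. The function $a\mapsto|\langle\zeta(l),e_t(a)\rangle|$ is nonzero and tends to $0$ as $|a-a_0|\to\infty$. Let $\xi(l)$ be the circumcenter of the bounded open set on which it exceeds half its supremum. Then $\xi:L\to\cA$ is measurable and equivariant.

For each $k\in L$, the function $l\mapsto|\xi(lk)-\xi(l)|$ is invariant, so it equals a constant $d(k)$. Translations are continuous in measure, so $d(k)\to0$ as $k\to1$. Convolving $\xi$ on the right with an approximate identity therefore gives continuous equivariant maps.

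(4) Suppose that a quotient $\overline\La$ of $\La$ acts metrically properly on $\cA$. Sending $a\in\cA$ to the set of $g\in\overline\La$ that minimize $|a-ga_0|$ is an equivariant map to the nonempty finite subsets of $\overline\La$. By (3) and (1), $\overline\La$ is finite. If a subgroup of index $n$ had an infinite a-T-menable quotient $B$, then $\La$ would have an infinite quotient inside the a-T-menable group $B^n\rtimes\mathrm{Sym}(n)$.
\end{proof}

\section{A locally compact group associated with a rigid action}

Let $Y$ be an ergodic measured $G$-space. The $\sigma$-algebra generated by all equivariant maps from $Y$ to representations is countably generated modulo null sets, and each such map has constant norm. A weighted direct sum of countably many of them is therefore an equivariant map $\iota$, from $Y$ to the unit sphere of a representation, through which all the others factor. We call this sphere, with the measure $\iota_*\nu$, the \emph{linear factor} $Y^{\mathrm{lin}}$. It has the same spaces $E(\pi)$ as $Y$. In particular, it is rigid if $Y$ is.

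\begin{Thm}\label{thm:structure}
Let $Y$ be an ergodic rigid $G$-space. There are a subgroup $\La\le G$, a homomorphism with dense image from $\La$ to an almost connected locally compact group $L$, and a compact subgroup $K\le L$ such that
\[ Y^{\mathrm{lin}}\cong G\times_\La L/K. \]
The action of $\La$ on $L$ has property (T).
\end{Thm}

The idea is to apply rigidity to the Koopman representation of $Y^{\mathrm{lin}}$ itself. One would like to use the measure $\nu$ conditioned on a small ball around a point, but the Lebesgue density theorem fails in Hilbert space. We use instead the cells cut out by random hyperplanes, a device familiar from \cite{GW}, for which the martingale convergence theorem is available.

\begin{proof}
We may assume that $Y=Y^{\mathrm{lin}}$ is the unit sphere of a representation $\cH$.

\step{Step 1. An equivariant Markov kernel.}
Let $\Omega$ be the Gaussian probability space of $\cH^{\oplus\IN}$. Thus $G$ preserves the measure on $\Omega$, and there are equivariant linear isometries $\gamma_j:\cH\to L^2(\Omega)$, $j\ge1$, forming independent centered Gaussian processes. Choose jointly measurable versions of
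\[ s_j(y,\omega)=\operatorname{sign}\gamma_j(y)(\omega), \]
and put
\[ C_k(y,\omega)=\{y'\in Y:\ s_j(y',\omega)=s_j(y,\omega)\text{ for all }j\le k\}. \]
Then $C_k(gy,g\omega)=gC_k(y,\omega)$ modulo null sets. By the law of large numbers,
\[ \frac1k\sum_{j\le k}s_j(y,\omega)\gamma_j(e)(\omega)\longrightarrow\sqrt{2/\pi}\,\langle y,e\rangle \]
almost everywhere, for each $e\in\cH$. So for almost every $\omega$, the increasing finite partitions into the cells $C_k(\cdot,\omega)$ generate the $\sigma$-algebra of $Y$ modulo null sets.

Define probability measures
\[ \nu^k_y=\int_\Omega\nu\big(\,\cdot\mid C_k(y,\omega)\big)\,d\omega. \]
They are absolutely continuous, and their density $p_k(y,y')=(d\nu_y^k/d\nu)(y')$ is symmetric in $y$ and $y'$. Fix $g\in G$ and write $g^{-1}\nu=r\nu$. The measure $g^{-1}\nu^k_{gy}$ is given by the formula for $\nu^k_y$ with $r\nu$ in place of $\nu$. For a cell $C$, let $\mathbb E_C$ denote the $\nu$-average over $C$. Then
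\[ \big\|(r\nu)(\,\cdot\mid C)-\nu(\,\cdot\mid C)\big\|_1=\frac{\mathbb E_C|r-\mathbb E_Cr|}{\mathbb E_Cr}. \]
For $C=C_k(y,\omega)$, the martingale convergence theorem shows that the numerator tends to $0$ in measure and that the denominator tends to $r(y)>0$. The quotient is at most $2$. Hence $\|\nu^k_{gy}-g\nu^k_y\|_1\to0$ in measure.

It follows that the maps $y\mapsto\sqrt{p_k(y,\cdot)}$ into the Koopman representation $L^2(Y)$ are almost equivariant. By rigidity, there is an equivariant $\zeta\in L^2(Y;L^2(Y))=L^2(Y\times Y)$ with $\|\zeta-\sqrt{p_k}\|_2<1/2$ for some $k$. The set
\[ \cN=\{(y,y'):\ \zeta(y,y')\zeta(y',y)\ne0\} \]
is symmetric and $G$-invariant. It has positive measure. Otherwise $\zeta$ would vanish on a set carrying at least half of the symmetric density $p_k$, and $\|\zeta-\sqrt{p_k}\|_2^2\ge1/2$.

The measures $1_\cN(y,\cdot)\zeta(y,\cdot)^2\nu$ depend equivariantly on $y$, so their total mass is a positive constant. Normalizing them gives an equivariant Markov kernel $y\mapsto n_y$ whose density is positive exactly on $\cN$.

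\step{Step 2. The subgroup $\La$.}
The sets $C\subseteq Y$ for which $\cN\cap(C\times(Y\setminus C))$ is null form a $G$-invariant $\sigma$-algebra $\mathfrak S$. If $\mathfrak S$ had no atom, then $\cN$ would lie in $\bigcup_iC_i\times C_i$ for partitions into sets $C_i$ of arbitrarily small measure, and would be null. Let $Y_0$ be an atom and $\La$ its stabilizer. By ergodicity, $Y=G\times_\La Y_0$ and $\La$ acts ergodically on $Y_0$.

Put $m_y=\sum_{j\ge1}2^{-j}n^{(j)}_y$, where $n^{(j)}$ is the $j$-th iterate of the kernel. For almost every $y\in Y_0$, the density of $m_y$ is positive exactly on some subset $C$ of $Y_0$. Since $\int n_{y'}\,dm_y(y')\le2m_y$, we have $n_{y'}(Y\setminus C)=0$ for almost every $y'\in C$. Thus $C\in\mathfrak S$, and so $C=Y_0$. We have obtained a $\La$-equivariant family of probability measures $m_y$ on $Y_0$, each equivalent to $\nu|_{Y_0}$.

\step{Step 3. A transitive group of isometries.}
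Embed $Y_0$ by $y\mapsto(y,m_y)$ in the complete separable metric space $\cH\times L^1(Y_0)$, on which $\La$ acts isometrically. Let $\nu_0$ be the normalized image of $\nu|_{Y_0}$, and let $X$ be its support. The second coordinate of a point $x\in X$ defines a probability measure $m_x\ll\nu_0$ on $X$. The map $x\mapsto m_x$ is $\La$-equivariant and continuous in total variation, and $m_x\sim\nu_0$ for almost every $x$.

Let $L$ be the closure of the image of $\La$ in the Polish group $\operatorname{Isom}(X)$. By continuity, $lm_x=m_{lx}$ for all $l\in L$ and $x\in X$. By ergodicity we can choose $x_0\in X$ with dense $\La$-orbit and $m_{x_0}\sim\nu_0$. Then $l\nu_0\sim m_{lx_0}\ll\nu_0$ for all $l$, so $\nu_0$ is quasi-invariant under $L$.

We claim that if $l_nx_0\to x$ and $m_x\sim\nu_0$, then $(l_n)$ has a convergent subsequence in $L$. Indeed, $l_nm_{x_0}\to m_x$ in total variation. For $p\in X$ and $\eps>0$, it follows that
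\[ m_x\big(B(l_np,\eps)\big)\longrightarrow m_{x_0}\big(B(p,\eps)\big)>0. \]
So no subsequence of $(l_np)$ is $2\eps$-separated, and $\{l_np\}$ is totally bounded. The same holds for $\{l_n^{-1}p\}$, by exchanging $x$ and $x_0$. A diagonal argument over a countable dense set of points $p$ proves the claim.

By the claim, the stabilizer $K$ of $x_0$ in $L$ is compact and the orbit $Lx_0$ is conull. Thus $Y_0\cong L/K$, with an $L$-quasi-invariant measure.

\step{Step 4. Local compactness.}
Lifting $\nu_0$ with the Haar measure of $K$ gives a left quasi-invariant probability measure on $L$. Such a Polish group is locally compact, by the argument of Mackey and Weil \cite{Mac}. A compact set of positive measure generates a $\sigma$-compact subgroup, all of whose cosets have positive measure. So there are countably many cosets, $L$ is $\sigma$-compact, and Baire's theorem applies. In particular, $\nu_0$ lies in the Haar class of $L/K$.

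By van Dantzig's theorem, $K$ lies in an open almost connected subgroup $L'\le L$. If $\La'$ is the preimage of $L'$, then $L/K=\La\times_{\La'}L'/K$ by density. We replace $(\La,L)$ by $(\La',L')$. The last assertion of the theorem follows from Lemmas~\ref{lem:induction} and~\ref{lem:translation}.
\end{proof}

\begin{Cor}\label{cor:lie}
If $G$ has an ergodic rigid space that is not proper, then some infinite subgroup of $G$ is Kazhdan over a connected Lie group.
\end{Cor}

\begin{proof}
Take $\La$ and $L$ as in Theorem~\ref{thm:structure}. If $\La$ were finite, then $Y^{\mathrm{lin}}$, and hence $Y$, would be proper. By the Gleason--Yamabe theorem \cite{MZ}, $L$ has a compact normal subgroup $N$ such that $L/N$ is a Lie group with finitely many components. Let $Q$ be the identity component of $L/N$, and $H\le\La$ its preimage. Then $H$ is infinite and $L/N=\La\times_HQ$. By Lemmas~\ref{lem:induction} and~\ref{lem:translation}, the action of $H$ on $Q$ has property (T).
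\end{proof}

\section{Proper algebras and $KK^G$-theory}

In this section we work relative to a nonempty compact metrizable $G$-space $Z$ and consider the following condition.
\begin{equation}\tag{$\mathrm R_Z$}
\text{Every ergodic rigid $G$-space with an equivariant map to $Z$ is proper.}
\end{equation}
For Theorem~\ref{thm:main}, $Z$ is a point. The general case is needed for Theorem~\ref{thm:injectivity}.

\begin{Thm}\label{thm:factor}
Assume $(\mathrm R_Z)$. There are a separable proper $G$-$C^*$-algebra $\cP$ and classes $\beta\in KK^G(\IC,\cP)$ and $\alpha\in KK^G(\cP,C(Z))$ such that $\beta\ox_\cP\alpha$ is the class of the unit map $\IC\to C(Z)$.
\end{Thm}

\subsection{A nonlinear change of coordinates}

Let $G$ act diagonally on $\bY=Z\times\cU^{\IN}$. We write points as $y=(z,v_1,v_2,\dots)$. Each coordinate $v_i:\bY\to\cU$ is an equivariant map.

Fix a countable dense invariant subset of $\cU$. Consider the algebra of real functions on $\bY$ generated by $C(Z,\IR)$ and the functions $\arctan\langle v_i,e\rangle$, with $e$ in that subset. Its uniform closure defines a metrizable equivariant compactification $\overline\bY$, into which $\bY$ maps injectively. An \emph{elementary map} is a finite sum $\sum_k\varphi_ke_k$, with $\varphi_k$ in the algebra and $e_k\in\cU$. Elementary maps are dense in the separable space $C(\overline\bY,\cU)$, and each involves only finitely many coordinates. We can therefore fix elementary maps $f_1,f_2,\dots$ such that
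\begin{itemize}
\item $f_i$ depends only on $z,v_1,\dots,v_{i-1}$;
\item every tail of the sequence $(f_i)$ is dense in $C(\overline\bY,\cU)$.
\end{itemize}

Below, $S$ denotes a finite symmetric subset of $G$ containing $1$. Put
\[ \delta_S(f)=\max_{s\in S}\sup_y|sf(y)-f(sy)|,\qquad \delta_i(S)=\delta_S(f_i)+2^{-i}. \]
A \emph{weight} is a sequence $c=(c_i)$ of positive numbers such that
\[ \cost_S(c)=\sum_ic_i\,\delta_i(S)^2 \]
is finite for every $S$. Given a weight, define
\[ r_c(y)^2=\sum_ic_i|v_i-f_i(y)|^2,\qquad \bY_c(R)=\{y\in\bY:\ r_c(y)\le R\}. \]
The triangle inequality gives
\begin{equation}\label{eq:lipschitz}
r_c(sy)\le r_c(y)+\cost_S(c)^{1/2}\qquad(s\in S).
\end{equation}
Each coordinate is bounded on $\bY_c(R)$, and $r_c$ is lower semicontinuous for the product of the weak topologies. Hence $\bY_c(R)$ is a compact subset of $\overline\bY$, on which each function $|v_i-f_i|^2$ is bounded and lower semicontinuous.

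We shall use the following smoothing twice. For a continuous $u:\overline\bY\to[0,1]$ and $m\in\IN$, put
\[ u^{[m]}(y)=\max_{0\le k\le m}\ \max_{g\in S^k}\ (1-k/m)\,u(gy). \]
Then $u\le u^{[m]}\le1$, the support of $u^{[m]}$ lies in $S^m\operatorname{supp}(u)$, and $|u^{[m]}(sy)-u^{[m]}(y)|\le1/m$ for $s\in S$.

The next lemma is where $(\mathrm R_Z)$ enters. Its use of convex duality to produce a Poincar\'e inequality is in the spirit of \cite{Tes}. Let $\mathcal X$ be the convex set of continuous maps $p:\overline\bY\to\Prob(J)$, where $J$ ranges over the finite subsets of $G$, and put
\[ D_p(y)=\sum_{s\in S}\|sp(y)-p(sy)\|_1. \]

\begin{Lem}\label{lem:minimax}
Assume $(\mathrm R_Z)$. For all $S$, $R>0$ and $\eps>0$, there are a weight $c$ with $\cost_S(c)\le1$ and a map $p\in\mathcal X$ such that $D_p<\eps$ on $\bY_c(R)$.
\end{Lem}

\begin{proof}
Suppose that the statement fails for $S,R,\eps$. Write $\delta_i=\delta_i(S)$.

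\step{Step 1. A Poincar\'e inequality.}
The integral $\int D_p\,d\nu$ is convex in $p$, and continuous and affine in $\nu$. By the minimax theorem \cite{Fan}, for every weight $c$ with $\cost_S(c)\le1$ there is $\nu\in\Prob(\bY_c(R))$ such that
\begin{equation}\label{eq:bad}
\int D_p\,d\nu\ge\eps\qquad\text{for all }p\in\mathcal X.
\end{equation}
Fix a weight $c^0$ with $\cost_S(c^0)\le1/2$. Let $\cM$ be the compact convex set of all $\nu\in\Prob(\bY_{c^0}(R))$ that satisfy \eqref{eq:bad}.

For a finitely supported probability vector $(q_i)$, the weight $c_i=c^0_i+q_i/(2\delta_i^2)$ has cost at most $1$, and $\bY_c(R)\subseteq\bY_{c^0}(R)$. So some $\nu\in\cM$ satisfies
\[ \sum_i\frac{q_i}{\delta_i^2}\int|v_i-f_i|^2\,d\nu\le2R^2. \]
The left side is affine in $q$, and affine and lower semicontinuous in $\nu$. By the minimax theorem again, a single $\nu\in\cM$ satisfies this inequality for all $q$. That is, $\|v_i-f_i\|_{L^2(\nu)}\le\sqrt2R\,\delta_i$ for all $i$. Since every tail of $(f_i)$ is dense,
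\begin{equation}\label{eq:poincare}
\inf_i\|f-v_i\|_{L^2(\nu)}\le\sqrt2R\,\delta_S(f)\qquad\text{for all }f\in C(\overline\bY,\cU).
\end{equation}

\step{Step 2. Rigidity.}
The measure $\bar\nu=\sum_ga_g\,g\nu$ on $\bY$ is quasi-invariant. We show that $(\bY,\bar\nu)$ is rigid, using Lemma~\ref{lem:universal}. Let $\xi_n$ be an almost equivariant sequence of maps into the unit ball of $\cU$. After a perturbation that tends to $0$ in measure, we may assume that each $\xi_n$ is continuous on $\overline\bY$. Fix $m$ and put
\[ d_n(y)=\max_{s\in S}|s\xi_n(y)-\xi_n(sy)|,\qquad u_n=\min\{1,md_n\},\qquad \xi_n'=(1-u_n^{[m]})\,\xi_n. \]
Since $(1-u_n)d_n\le1/m$, we have $\delta_S(\xi'_n)\le2/m$. Moreover, $u_n^{[m]}\to0$ in measure as $n\to\infty$. By \eqref{eq:poincare},
\[ \limsup_n\ \inf_i\|\xi_n-v_i\|_{L^2(\nu)}\le3R/m. \]
As $m$ is arbitrary, there are indices $i_n$ with $\xi_n-v_{i_n}\to0$ in $\nu$-measure. The maps $v_{i_n}$ are equivariant and the $\xi_n$ are almost equivariant. So the same convergence holds for every measure $g\nu$, and hence for $\bar\nu$.

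\step{Step 3. The contradiction.}
By Lemma~\ref{lem:components} and $(\mathrm R_Z)$, there is an equivariant map $(\bY,\bar\nu)\to\Prob(G)$. It is a limit in $\bar\nu$-measure of maps $p_n\in\mathcal X$. Then $\int D_{p_n}\,d\nu\to0$, contrary to \eqref{eq:bad}.
\end{proof}

Call a set $C\subseteq\bY$ \emph{wandering} if $gC\cap C\neq\emptyset$ for only finitely many $g\in G$.

\begin{Pro}\label{pro:wandering}
Assume $(\mathrm R_Z)$. There is a weight $c$ such that $\bY_c(R)$ is wandering for every $R$.
\end{Pro}

\begin{proof}
First fix $S$ and an integer $R\ge1$. We find a weight $c'$ with $\cost_S(c')\le2$ such that $\bY_{c'}(R)$ is wandering.

Put $m=40R$. Apply Lemma~\ref{lem:minimax} with radius $R+m$ and $\eps=m^{-2}$ to obtain $c$ and $p:\overline\bY\to\Prob(J)$. By \eqref{eq:lipschitz}, $S^m\bY_c(R)$ lies in the open set $\{D_p<\eps\}$. Choose a continuous $u:\overline\bY\to[0,1]$, equal to $1$ on $\bY_c(R)$, such that $S^m\operatorname{supp}(u)$ lies in the same open set. The map
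\[ f=10R\,u^{[m]}\sqrt p:\ \overline\bY\to\ell^2(G)\subseteq\cU \]
satisfies $\delta_S(f)\le10R(\sqrt\eps+1/m)=1/2$. Choose $i$ with $\|f_i-f\|_\infty\le1$ and $\delta_i(S)\le1$, and define $c'$ by adding $1$ to $c_i$.

On $\bY_{c'}(R)$ we have $|v_i-10R\sqrt p|\le2R$. If $y$ and $gy$ both lie in this set, the equivariance of $v_i$ gives
\[ |g\sqrt{p(y)}-\sqrt{p(gy)}|\le2/5. \]
These are unit vectors supported in $gJ$ and in $J$, so $g\in JJ^{-1}$. Thus $\bY_{c'}(R)$ is wandering.

Now let $S_n$ increase to $G$, and let $c^{(n)}$ be the weight just constructed for $S_n$ and $R=n2^n$. Since $\delta_i(S_n)\ge2^{-i}$, we have $c_i^{(n)}\le2\cdot4^i$. So $c=\sum_n4^{-n}c^{(n)}$ has finite entries. It is a weight, because $\cost_S(c^{(n)})\le2$ whenever $S\subseteq S_n$. Finally, $\bY_c(n)\subseteq\bY_{c^{(n)}}(n2^n)$ for all $n$.
\end{proof}

\subsection{Bott periodicity for a linear action}

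We recall what we need from \cite{HKT,HK}; see also \cite{GH}. Let $V$ be an infinite-dimensional representation of $G$. Let $\cS=C_0(\IR)$, graded by parity, and let $X$ be its coordinate function. For a finite-dimensional subspace $W\subseteq V$, put
\[ \cA(W)=\cS\,\widehat\ox\,C_0(W,\Cliff W). \]
Write $\cl(v)$ for Clifford multiplication by $v$, and $C_W$ for the function $w\mapsto\cl(w)$ on $W$. For $W\subseteq W'$, the formula $\varphi\,\widehat\ox\,a\mapsto\varphi(X+C_{W'\ominus W})\,a$ defines an embedding $\cA(W)\to\cA(W')$. The direct limit $\cA(V)$ is a separable nuclear $G$-$C^*$-algebra. The algebras $\cA(W)$, for $W$ inside a given dense subspace of $V$, have dense union. The inclusion $\cS=\cA(0)\to\cA(V)$ is the functional calculus of a $G$-invariant unbounded self-adjoint multiplier $T$, which equals $X+C_W$ on $\cA(W)$.

Choose finite-dimensional subspaces $0=W_0\subseteq W_1\subseteq\cdots$ with dense invariant union, such that each $g\in G$ maps $W_n$ into $W_{n+1}$ for all large $n$. Let $h$ be the operator equal to $n$ on $W_{n+1}\ominus W_n$. Then $ghg^{-1}-h$ is bounded for every $g$.

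Let $\cF=\mathrm{Sym}(V_\IC)\ox\bigwedge(V_\IC)$ be the Fock space, with its natural $G$-action, grading operator $\epsilon$ and number operator $N$. Let $a_j$ and $\psi_j$ be the bosonic and fermionic annihilation operators of an orthonormal eigenbasis of $h$. For a symmetric operator $M$ on $\bigcup_nW_n$, the \emph{Bott--Dirac operator} with weight $M$ is
\[ B(M)=\sqrt2\sum_{j,k}M_{jk}(a_j^*\psi_k+a_j\psi_k^*). \]
It commutes with $N$ and satisfies $gB(M)g^{-1}=B(gMg^{-1})$. Its square is twice the additive second quantization of $M^2$. In particular, $B(M)^2\le2\|M\|^2N$ if $M$ is bounded, and $B(M)^2\ge2N$ if $M\ge1$.

From now on we forget the gradings of our $C^*$-algebras. Then $\cS\,\widehat\ox\,\cK(\cF)\cong C_0(\IR)\ox\cK(\cF)$, with $X$ corresponding to $x\epsilon$. The following is the Dirac asymptotic morphism, written in the Fock model after the usual rescaling.

\begin{Thm}[\cite{HKT,HK}]\label{thm:HK}
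There is an asymptotically equivariant asymptotic morphism $\alpha_t:\cA(V)\to C_0(\IR)\ox\cK(\cF)$, $t\ge1$, such that
\[ \lim_{t\to\infty}\big\|\alpha_t(\varphi(T))-\varphi\big(x\epsilon+t^{-1}B(1+t^{-1}h)\big)\big\|=0\qquad\text{for all }\varphi\in C_0(\IR). \]
\end{Thm}

To obtain Kasparov cycles, the operators must be modified at high energy. In \cite{HK} this is done by a noncommutative functional calculus; see also \cite{Nis}. The following truncation suffices here. Put $\kappa(u)=\min\{1,1/u\}$ and $\chi(u)=u(1+u^2)^{-1/2}$, and set
\[ T_t=x\epsilon+t^{-1}B(1)+t^{-2}\kappa(N/t^3)B(h),\qquad F_t=\chi(T_t). \]

\begin{Lem}\label{lem:cycle}
\leavevmode
\begin{enumerate}
\item For $\varphi\in C_0(\IR)$, we have $\alpha_t(\varphi(T))-\varphi(T_t)\to0$.
\item The functions $t\mapsto F_t^2-1$ and $t\mapsto g(F_t)-F_t$ are norm continuous with values in $C_0(\IR)\ox\cK(\cF)$, and the second tends to $0$.
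\item The class of $F_1$ in $KK_1^G(\IC,C_0(\IR))$ is the Bott generator.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) On the subspace $N\le t^3$, the operator $T_t$ agrees with the operator in Theorem~\ref{thm:HK}. On the complement, both have absolute value at least $\sqrt{2t}$.

(2) The operators $T_t-x\epsilon$ are direct sums of finite matrices, for a decomposition of $\cF$ that does not depend on $t$. Their eigenvalues tend to infinity in absolute value, locally uniformly in $t$. This holds on each subspace $N=n$ because $h$ has compact resolvent, and there the eigenvalues have absolute value at least $\sqrt{2n}/t$. So the resolvent of $T_t$ is a continuous function of $t$ with values in $C_0(\IR)\ox\cK(\cF)$. Furthermore,
\[ \|gT_tg^{-1}-T_t\|=t^{-2}\|\kappa(N/t^3)B(ghg^{-1}-h)\|\le\sqrt2\,t^{-1/2}\|ghg^{-1}-h\|. \]
The claims now follow from the usual integral formula for $\chi$ in terms of resolvents.

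(3) On the vacuum vector, $F_1$ is the function $\chi(x)$, which represents the Bott generator. On the orthogonal complement, consider the invertible operators
\[ T^s=x\epsilon+B(1)+s\,\kappa(N)B(h),\qquad s\in[0,1]. \]
For $s>0$ they have resolvent in $C_0(\IR)\ox\cK$, and $\|gT^sg^{-1}-T^s\|=O(s)$. So $\operatorname{sign}(T^s)$ is a homotopy of Kasparov cycles. It is a compact perturbation of $F_1$ at $s=1$, and it is degenerate at $s=0$.
\end{proof}

\subsection{The proper algebra}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Take the weight $c$ from Proposition~\ref{pro:wandering}. Let $V=\bigoplus_iV_i$, where $V_i$ is $\cU$ with its inner product multiplied by $c_i$. We regard $f_i$ as a map $Z\times V\to V_i$. Put
\[ A=C(Z)\ox\cA(V),\qquad \cB=C(Z)\ox C_0(\IR)\ox\cK(\cF),\qquad F=\chi(T). \]

\step{Step 1. A new action on $A$.}
For $\tau\ge0$, let $\lambda_i(\tau)=\min\{1,\max\{0,\tau-i+1\}\}$ and
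\[ \Phi_\tau(z,v)=\Big(z,\ v-\sum_i\lambda_i(\tau)f_i(z,v)\Big). \]
Since $f_i$ depends only on the earlier coordinates, $\Phi_\tau$ is a homeomorphism of $Z\times V$. The sum is bounded. It takes values in a finite-dimensional subspace $W$, and depends only on $z$ and the projection of $v$ to $W$. Composition with $\Phi_\tau$ therefore defines compatible automorphisms of the algebras $C(Z)\ox\cA(W')$ for $W'\supseteq W$, and hence an automorphism $\theta_\tau$ of $A$. It is point-norm continuous in $\tau$, and $\theta_0=\mathrm{id}$.

Put $g_\tau=\theta_\tau^{-1}g\,\theta_\tau$. We claim that $g_\tau(a)$ converges as $\tau\to\infty$, for every $a\in A$. It suffices to consider products
\[ a=\varphi(T)\,u\,\cl(e_1)\cdots\cl(e_k), \]
where $\varphi\in C_0(\IR)$, the $e_j$ lie in the algebraic direct sum of the $V_i$, and $u$ is a bounded continuous function of $z$ and of finitely many coordinates $\langle v,e\rangle$ with $e$ in that direct sum. These products span a dense subspace.

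We have $g_\tau(\cl(e))=\cl(ge)$. By triangularity, $g_\tau(u)=u\circ\Phi_\tau g^{-1}\Phi_\tau^{-1}$ is independent of $\tau$ for large $\tau$. Finally,
\[ g_\tau(T)=T+\cl(b_\tau),\qquad b_\tau=\sum_i\lambda_i(\tau)\big(f_i-gf_i(g^{-1}\,\cdot\,)\big)\circ\Phi_\tau^{-1}. \]
The $i$-th term of $b_\tau$ takes values in $V_i$ and is independent of $\tau$ for $\tau\ge i$. Its norm is at most $\sqrt{c_i}\,\delta_i(S)$ if $g\in S$. Since $\cost_S(c)<\infty$, the maps $b_\tau$ converge uniformly. So $g_\tau(\varphi(T))$ converges in norm, which proves the claim. For the same reason, $g_\tau(F)$ converges in norm.

The limits $g\star a=\lim_\tau g_\tau(a)$ define an action of $G$. Let $\cP$ be the algebra $A$ with this action. Since $T$ has resolvent in $A$ and is changed only by bounded perturbations, $\theta_\tau(F)-F$ and $g\star F-F$ belong to $A$.

\step{Step 2. Properness.}
The scalar-valued functions in the algebras $C(Z)\ox\cA(W)$ that are even in $X$ generate a central subalgebra $C_0(\widehat Y)\subseteq A$ containing an approximate unit. It is preserved by all $g_\tau$, and hence by the new action. A point of $\widehat Y$ determines a point $z\in Z$, a vector $w\in V$, and a value $\varrho$ of the continuous function $T^2$, with $|w|^2\le\varrho$. Map it to the point $y=(z,v_1,v_2,\dots)\in\bY$ defined recursively by
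\[ v_i=w_i+f_i(z,v_1,\dots,v_{i-1}). \]
By the formula for $g_\tau(u)$, this map is equivariant for the new action. Also $r_c(y)^2=|w|^2\le\varrho$. So compact subsets of $\widehat Y$ are mapped into the wandering sets $\bY_c(R)$. Hence $G$ acts properly on $\widehat Y$, and $\cP$ is a proper $G$-$C^*$-algebra.

\step{Step 3. A deformation of $\cP$.}
By nuclearity and the Choi--Effros theorem, we may take the maps $\alpha_t$ to be completely positive contractions. Tensor them with the identity of $C(Z)$, and extend them linearly to the $C^*$-algebra $A^+=A+\IC1+\IC F$ by $\alpha_t(1)=1$ and $\alpha_t(F)=F_t$. By Lemma~\ref{lem:cycle}, the functions
\begin{equation}\label{eq:defects}
t\mapsto\alpha_t(aa')-\alpha_t(a)\alpha_t(a'),\qquad t\mapsto g(\alpha_t(a))-\alpha_t(ga)
\end{equation}
lie in $C_0([1,\infty),\cB)$ for all $a,a'\in A^+$ and $g\in G$. For a product $Fa$ with $a\in A$, one checks this on the dense set of elements $a=\varphi(T)a''$.

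The $\alpha_t$ are linear and uniformly bounded, so the convergence in \eqref{eq:defects} is uniform on compact subsets of $A^+$. A diagonal argument gives a continuous function $\tau(t)$, with $\tau(1)=0$, which tends to infinity so slowly that \eqref{eq:defects} still tends to $0$ when $a$ and $a'$ are replaced by $\theta_{\tau(t)}(a)$ and $\theta_{\tau(t)}(a')$. Put $\Psi_t=\alpha_t\circ\theta_{\tau(t)}$. This family is asymptotically multiplicative on $A^+$. It is asymptotically equivariant for the new action, because
\[ g(\Psi_t(a))-\Psi_t(g_{\tau(t)}a)\to0\qquad\text{and}\qquad g_{\tau(t)}a\to g\star a. \]
Therefore
\[ \cD=\big\{(a,b)\in\cP\oplus C_b([1,\infty),\cB):\ b(t)-\Psi_t(a)\to0\big\} \]
is a separable $G$-$C^*$-algebra. It fits into an extension
\[ 0\to C_0([1,\infty),\cB)\to\cD\xrightarrow{\ q\ }\cP\to0 \]
with the completely positive contractive section $\sigma(a)=(a,\Psi_\bullet(a))$.

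The pair $\widetilde F=(F,\Psi_\bullet(F))$ is a self-adjoint multiplier of $\cD$, and $\widetilde F^2-1$ and $g(\widetilde F)-\widetilde F$ belong to $\cD$. So it defines a class $[\widetilde F]\in KK^G_1(\IC,\cD)$. Evaluation at $t=1$ sends it to $[F_1]$. By Lemma~\ref{lem:cycle}(3), this is the product of the Bott generator with the unit map of $C(Z)$.

\step{Step 4. The map $q$ is a $KK^G$-equivalence.}
The kernel of $q$ is equivariantly contractible. By Morita invariance and the exactness of $KK^G$ on equivariantly semisplit extensions \cite{BS,MN}, it suffices to find an equivariant completely positive contractive section after tensoring with $\cK(\ell^2G)$.

Since $\widehat Y$ is proper, there are functions $\phi_j\in C_c(\widehat Y)$, $\phi_j\ge0$, such that $\sum_{g,j}(g\star\phi_j)^2=1$ is a locally finite sum. The completely positive map
\[ \sigma_{g,j}(a)=g\big(\sigma(\phi_j\,(g^{-1}\star a)\,\phi_j)\big) \]
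lifts multiplication by $(g\star\phi_j)^2$. Any sum of finitely many of the elements $g(\sigma(\phi_j^2))$ maps to a contraction in $\cP$, so its norm at time $t$ has limit superior at most $1$. Enumerate the pairs $(g,j)$ and switch on the corresponding terms one at a time, sufficiently late. After multiplying by a common factor that tends to $1$, we obtain continuous functions $\eta_{g,j}:[1,\infty)\to[0,1]$, locally finite in $t$ and each tending to $1$, such that
\[ \Big\|\sum_{g,j}\eta_{g,j}(t)^2\,g(\sigma(\phi_j^2))(t)\Big\|\le1\qquad\text{for all }t. \]
For the matrix units $e_{k,k'}$ of $\cK(\ell^2G)$, define
\[ \widetilde\sigma(a\ox e_{k,k'})=\sum_{g,j}\eta_{k^{-1}g,j}\,\eta_{k'^{-1}g,j}\,\sigma_{g,j}(a)\ox e_{k,k'}. \]
For $a\in C_c(\widehat Y)\cP$ the sum is finite and lifts $a\ox e_{k,k'}$. Each term is the compression of $\sigma_{g,j}\ox\mathrm{id}$ by a diagonal matrix, so $\widetilde\sigma$ is completely positive. Testing on an approximate unit and using the displayed bound shows that it is contractive. It is equivariant because $\sigma_{kg,j}(k\star a)=k(\sigma_{g,j}(a))$. Its continuous extension is the required section.

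Now put $\beta=q_*[\widetilde F]\in KK^G_1(\IC,\cP)$. Let $\alpha\in KK^G_1(\cP,C(Z))$ be the composite of $q^{-1}$, evaluation at $1$, Morita equivalence and the inverse of the Bott generator. By Step 3, $\beta\ox_\cP\alpha$ is the unit map. Replacing $\cP$ by its suspension puts both classes in degree $0$.
\end{proof}

\subsection{Rigid actions obstruct $K$-amenability}

Recall that $G$ is \emph{$K$-amenable} if $1\in KK^G(\IC,\IC)$ is represented by a Fredholm module whose representation is weakly contained in the regular representation \cite{Cun}. For a Kazhdan group, one obtains an obstruction by restricting Fredholm modules to their invariant vectors. We use the spaces $E(\pi)$ in the same way.

\begin{Pro}\label{pro:obstruction}
If $G$ is $K$-amenable, then every ergodic rigid $G$-space $Y$ is proper.
\end{Pro}

\begin{proof}
Consider a homotopy from the unit module to a module as above. After adding a degenerate module and applying the stabilization theorem, it consists of a fixed graded Hilbert space $\cH$, strongly continuous paths of representations $\pi_t$, and a strongly continuous path of odd self-adjoint contractions $F_t$. The paths $F_t^2-1$ and $[F_t,\pi_t(g)]$ are norm continuous and compact. Write $\Pi_t=\Pi_{\pi_t}$, and let $F_t$ act pointwise on $L^2(Y;\cH)$. By ergodicity, elements of $E(\pi_t)$ have constant pointwise inner products. Below, $t_n\to t$ is a convergent sequence in $[0,1]$.

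\step{Step 1. The path $\Pi_t$ is strongly continuous.}
If $\xi\in E(\pi_t)$, then the constant sequence $\xi$ is almost equivariant for the $\pi_{t_n}$, so $\Pi_{t_n}\xi\to\xi$. As in Lemma~\ref{lem:universal}, weak cluster points of a bounded sequence $\xi_n\in E(\pi_{t_n})$ lie in $E(\pi_t)$. So if $\xi\perp E(\pi_t)$, then $\|\Pi_{t_n}\xi\|^2=\langle\Pi_{t_n}\xi,\xi\rangle\to0$.

\step{Step 2. If $\xi_n\in E(\pi_{t_n})$ is weakly null, then $\langle\xi_n(\cdot),e\rangle\to0$ in $L^2(Y)$ for every $e\in\cH$.}
First suppose that $t_n=t$ for all $n$. An orthonormal basis of $E(\pi_t)$ is orthonormal at almost every point. By Bessel's inequality, $\xi\mapsto\langle\xi(\cdot),e\rangle$ is a Hilbert--Schmidt operator on $E(\pi_t)$, and the claim follows.

In general, pass to a subsequence along which the rank-one operators $\xi_n(y)\xi_n(y)^*$ converge weak-$*$ to a bounded field $R(y)$ of positive Hilbert--Schmidt operators. It suffices to show that $R=0$. The field $R$ is equivariant for conjugation by $\pi_t$. So $\zeta_n=R\xi_n$ satisfies
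\[ \zeta_n(gy)-\pi_t(g)\zeta_n(y)=\pi_t(g)R(y)\big(\pi_t(g)^*\pi_{t_n}(g)-1\big)\xi_n(y). \]
This tends to $0$ because $R(y)$ is compact. By rigidity, $\zeta_n-\Pi_t\zeta_n\to0$. The sequence $\Pi_t\zeta_n$ is weakly null in $E(\pi_t)$. By the first case and the compactness of $R(y)$, we get $R\,\Pi_t\zeta_n\to0$ in $L^2$. Hence $R^2\xi_n\to0$, and
\[ \int_Y\tr(R^5)\,d\nu=\lim_n\int_Y|R^2\xi_n|^2\,d\nu=0. \]

\step{Step 3. An index.}
Let $\xi_n$ be weakly null in $L^2(Y;\cH)$. By Step 1, so is $\xi_n'=\Pi_{t_n}\xi_n$. By Step 2,
\[ (F_{t_n}^2-1)\xi'_n\to0\qquad\text{and}\qquad[F_{t_n},\pi_{t_n}(g)]\xi_n'\to0. \]
Thus $F_{t_n}\xi_n'$ is almost equivariant, and rigidity gives $(1-\Pi_{t_n})F_{t_n}\xi'_n\to0$.

A bounded strongly continuous path $C_t$ such that $C_{t_n}\xi_n\to0$ for all convergent $(t_n)$ and all weakly null $(\xi_n)$ is a norm continuous path of compact operators. Indeed, it is the uniform limit of the paths $C_te_k$, where the $e_k$ are finite-rank projections increasing to $1$. We apply this to $(F_t^2-1)\Pi_t$ and $(1-\Pi_t)F_t\Pi_t$. It follows that the spaces $E(\pi_t)$ and the operators $\Pi_tF_t\Pi_t$ form a Kasparov $(\IC,C[0,1])$-module. Its index is independent of $t$.

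Degenerate summands contribute $0$ to this index, and the unit module contributes $\dim E(1)=1$. Hence there is a nonzero $\xi\in E(\pi)$ for some $\pi$ weakly contained in the regular representation. By Voiculescu's theorem, $\pi\oplus\ell^2(G)^{\oplus\IN}$ is a limit of representations equivalent to $\ell^2(G)^{\oplus\IN}$. The constant sequence $\xi$ is almost equivariant for these. By rigidity, $E(\ell^2(G))\ne0$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let (R) be the condition $(\mathrm R_Z)$ for a one-point space $Z$.

The implication from (1) to (2) is standard \cite{HK,Tu}. The product $\beta\ox_\cP\alpha$ is represented on a Hilbert space with a nondegenerate covariant representation of the functions on a proper $G$-space, so its representation of $G$ embeds in a multiple of the regular one. Proposition~\ref{pro:obstruction} shows that (2) implies (R), and Theorem~\ref{thm:factor} shows that (R) implies (1).

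Since property (T) implies rigidity, (R) implies (4). If $H\le G$ is Kazhdan over $Q$, then $G\times_HQ$ is ergodic and has property (T) by Lemma~\ref{lem:induction}. Under (4), this forces $Q$ to be trivial and $H$ to be finite. So (4) implies (3). Finally, (3) implies (R) by Corollary~\ref{cor:lie}.
\end{proof}

\section{Applications to higher index theory}

\subsection{Examples and permanence properties}\label{sec:permanence}

\begin{proof}[Proof of Corollary~\ref{cor:permanence}]
In (a), (b) and (d), let $H\le G$ be Kazhdan over $Q$, through $\rho:H\to Q$. By Lemma~\ref{lem:technical}, $H$ is finitely generated and has no infinite amenable quotient.

(a) By the Tits alternative, $\Ad\rho(H)$ is virtually solvable, hence finite. So $Q$ is abelian. Then $\rho(H)$ is abelian, hence finite, and $Q$ is trivial. Thus $H$ is a Kazhdan group, and Theorem~\ref{thm:main} applies.

(b) An action of $H$ with unbounded orbits on a $\mathrm{CAT}(0)$ cube complex gives a countable $H$-set $I$ of half-spaces and a subset $C\subseteq I$ such that $|gC\,\triangle\,C|$ is finite for all $g\in H$, but unbounded. By Lemma~\ref{lem:technical}(3), there is an equivariant map $\xi:Q\to1_C+\ell^2(I)$. Then $q\mapsto\{\xi(q)>1/2\}$ is an equivariant map to the countable set of subsets of $I$ that differ from $C$ by a finite set. By Lemma~\ref{lem:technical}(1), one of these subsets has a finite orbit. So $|gC\,\triangle\,C|$ is bounded, a contradiction. Hence $H$ is finite.

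(c) Let $\Sigma$ be a measure equivalence coupling of $G$ and $G'$, and let $X'\subseteq\Sigma$ be a fundamental domain for $G'$. Suppose that $G'$ satisfies (R), and let $Y$ be an ergodic rigid $G$-space. For a representation $\pi$ of $G'$, let $\widehat\pi$ be the representation of $G$ on the $G'$-equivariant maps $\Sigma\to\cH_\pi$ that are square integrable over $X'$.

We claim that the $G'$-space $Y'=(Y\times\Sigma)/G$ is rigid. Regard an almost equivariant sequence on $Y'$ as a sequence of $G$-invariant maps $\xi_n$ on $Y\times\Sigma$. Let $\xi_n'$ be the $G'$-equivariant map that agrees with $\xi_n$ on $Y\times X'$. Then $\xi_n'-\xi_n\to0$ locally in measure. As $X'$ has finite measure, $y\mapsto\xi'_n(y,\cdot)$ is an almost equivariant sequence for the representations $\widehat\pi_n$. Its equivariant approximations are $G$-invariant, $G'$-equivariant maps on $Y\times\Sigma$, and this proves the claim.

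By Lemma~\ref{lem:components}, there is an equivariant map from $Y'$ to the unit sphere of $\ell^2(G')$. It defines a nonzero equivariant map from $Y$ to $\widehat{\ell^2(G')}=L^2(\Sigma)$, which is a multiple of $\ell^2(G)$. So $Y$ is proper.

(d) Suppose that $N$ is normal in $G$ and that $N$ and $G/N$ satisfy the conjecture. Let $\overline H=H/(H\cap N)$ and $\overline Q=Q/\overline{\rho(H\cap N)}$. Lift an almost equivariant sequence on the $\overline H$-space $\overline Q$ to $Q$. Its equivariant approximations are invariant under $\rho(H\cap N)$, hence under the closure of this group, so they descend to $\overline Q$. By Lemma~\ref{lem:translation}, $\overline H$ is Kazhdan over $\overline Q$, and is therefore finite. So $H$ is measure equivalent to its finite index subgroup $H\cap N$. By (c), $H$ satisfies the conjecture, and by Theorem~\ref{thm:main} it is finite.
\end{proof}

Theorem~\ref{thm:main} also gives the equivariant coarse Baum--Connes conjecture for subgroup actions, with no embedding hypothesis.

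\begin{Cor}
Let $G$ satisfy condition \textup{(3)} of Theorem~\ref{thm:main}, and give it a proper right-invariant metric. For every subgroup $\Gamma\le G$, acting by right translations, the equivariant coarse assembly map
\[ \lim_{d\to\infty}K_*^\Gamma(P_d(G))\to K_*(C^*(|G|)^\Gamma) \]
is an isomorphism. Here $P_d(G)$ is the Rips complex and $C^*(|G|)^\Gamma$ is the equivariant Roe algebra.
\end{Cor}

\begin{proof}
By \cite{Guo}, this map is the assembly map of the groupoid $G\ltimes\beta(G/\Gamma)$ with coefficients in $\ell^\infty(G,\cK)^\Gamma$. By \cite[Lemma 4.1]{STY}, it is the assembly map of $G$ with the same coefficients. This algebra is the direct limit of its separable invariant subalgebras, so Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Groups of circle diffeomorphisms}\label{sec:circle}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
By Corollary~\ref{cor:permanence}(d), we may assume that the group preserves orientation. Let $H$ be a subgroup that is Kazhdan over $Q$, through $\rho:H\to Q$. We must show that $H$ is finite.

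Let $H$ act on half-densities on $S^1\times S^1$, and let $\omega=|x-y|^{-1}\sqrt{dx\,dy}$ be the square root of the Liouville measure. Since $r>3/2$, we have $g\omega-\omega\in L^2(S^1\times S^1)$ for all $g\in H$ \cite{Nav}. The Liouville mass of a product of two disjoint arcs is the logarithm of a cross-ratio, and $g$ changes its square root by at most $\|g\omega-\omega\|_2$. So any set of elements on which $\|g\omega-\omega\|_2$ is bounded is uniformly quasisymmetric, in the sense of bounded distortion of cross-ratios.

By Lemma~\ref{lem:technical}(3), there is a continuous equivariant map $\xi:Q\to\omega+L^2(S^1\times S^1)$. Note that
\[ \|g\omega-\omega\|_2\le\|\xi(\rho(g))-\xi(1)\|_2+2\|\xi(1)-\omega\|_2. \]

\step{Case 1. The map $\xi$ is constant.}
Then $H$ is uniformly quasisymmetric, and is therefore conjugate to a subgroup of $PSL_2(\IR)$ \cite{Mar}. Countable subgroups of $PSL_2(\IR)$ are a-T-menable \cite{GHW}. By Lemma~\ref{lem:technical}(4), $H$ is finite.

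\step{Case 2. There is $q\in Q$ with $\varphi=\xi(q)-\xi(1)\ne0$.}
We claim that $\rho^{-1}(C)$ is relatively compact in $\operatorname{Homeo}(S^1)$ for every compact $C\subseteq Q$. This set is uniformly quasisymmetric. If it is not relatively compact, it contains a sequence $g_n$ that converges to a constant map, locally uniformly away from one point. Then $g_n\varphi\to0$ weakly in $L^2$. But we may assume that $\rho(g_n)$ converges. In that case
\[ g_n\varphi=\xi(\rho(g_n)q)-\xi(\rho(g_n)) \]
converges in norm, while $\|g_n\varphi\|_2=\|\varphi\|_2>0$. This proves the claim.

Let $\widehat H$ be the closure of $H$ in $\operatorname{Homeo}(S^1)\times Q$. By the claim, the projection $\widehat H\to Q$ is proper, and hence onto. Its kernel is a compact group of circle homeomorphisms, so it is conjugate into $SO(2)$. Thus $\widehat H$ is a Lie group with finitely many components. The subgroup $H^0=H\cap\widehat H^0$ has finite index in $H$ and is dense in the identity component $\widehat H^0$.

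Suppose that $\widehat H^0$ has a nontrivial orbit on the circle. By Lie's classification of transitive actions on one-dimensional manifolds (see \cite{Ghy}), it acts on this orbit through a nontrivial connected solvable group or through a covering group of $PSL_2(\IR)$. In either case $H^0$ has an infinite a-T-menable quotient, contrary to Lemma~\ref{lem:technical}(4). So $H^0$ acts trivially on the circle, and $H$ is finite.
\end{proof}

\subsection{Injectivity and expanders}\label{sec:injectivity}

We say that $G$ \emph{weakly contains expanders} if there are expander graphs $X_n$ of bounded degree, a finite set $S\subseteq G$ and maps $\phi_n:X_n\to G$ such that $\phi_n(x)^{-1}\phi_n(x')\in S$ for adjacent vertices $x,x'$, and
\[ \max_{g\in G}\frac{|\phi_n^{-1}(g)|}{|X_n|}\longrightarrow0. \]

\begin{proof}[Proof of Theorem~\ref{thm:injectivity}]
\emph{Step 1. A convex space satisfying $(\mathrm R_Z)$.}
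For each finitely generated subgroup $\La\le G$ that has an infinite exact quotient, choose one such quotient $\overline\La$, and a compact metrizable space $X_\La$ on which $\overline\La$ acts amenably \cite{Oza}. Let $Z_\La$ be the space of $\La$-equivariant maps $G\to\Prob(X_\La)$, with $G$ acting by right translation. Let $Z$ be the product of these countably many spaces. It is a compact convex metrizable $G$-space, with a $\La$-equivariant map to each $\Prob(X_\La)$.

Let $Y$ be an ergodic rigid $G$-space with an equivariant map to $Z$. Take $\La$, $L$ and $K$ from Theorem~\ref{thm:structure}, and let $Y_\La\subseteq Y$ be the preimage of $L/K$. Then $Y=G\times_\La Y_\La$. By Lemma~\ref{lem:induction} and its proof, $Y_\La$ is rigid, and every equivariant map from $Y_\La$ to a representation of $\La$ factors through $L/K$. By Lemma~\ref{lem:technical}(2), $\La$ is finitely generated.

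Suppose that $\La$ has an infinite exact quotient. Amenability gives continuous maps $X_\La\to\Prob(\overline\La)$ that are almost equivariant, uniformly on $X_\La$. Integrating them and composing with $Y_\La\to\Prob(X_\La)$ gives almost equivariant maps $Y_\La\to\Prob(\overline\La)$. Taking square roots and using rigidity, we obtain a nonzero equivariant map $L\to\ell^2(\overline\La)$. By \eqref{eq:argmax} and Lemma~\ref{lem:technical}(1), $\overline\La$ is finite, a contradiction.

So all exact quotients of $\La$ are finite. Let $N$ be a compact normal subgroup of $L$ such that $L/N$ is a Lie group with finitely many components. Linear groups are exact \cite{GHW}, so $\La$ has finite image in the adjoint representation of $L/N$. Hence the identity component of $L/N$ is abelian. The dense image of $\La$ in $L/N$ is then virtually abelian, hence finite. Thus $L$ is compact.

It follows that $\La$ is a Kazhdan group. Indeed, almost invariant unit vectors are close to equivariant maps on $L$, and the Haar means of these maps are nonzero invariant vectors. By the hypothesis of the theorem, $\La$ is finite. So $Y$ is proper, and $(\mathrm R_Z)$ holds.

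\step{Step 2. Split injectivity.}
We use Higson's convexity argument \cite{Hig}. The space $Z$ is equivariantly contractible for every finite subgroup of $G$, so the unit map induces an isomorphism
\[ u_*:K_*^{\mathrm{top}}(G;A)\to K_*^{\mathrm{top}}(G;A\ox C(Z)). \]
Take $\cP$, $\alpha$ and $\beta$ from Theorem~\ref{thm:factor}. Since $A\ox\cP$ is proper, $\mu_{A\ox\cP}$ is an isomorphism \cite{GHT}. By naturality, $u_*^{-1}\circ\alpha_*\circ\mu_{A\ox\cP}^{-1}\circ\beta_*$ is a left inverse of $\mu_A$.

\step{Step 3. Expanders.}
Suppose that $\phi_n:X_n\to G$ and $S$ are as in the definition. We may assume that $S$ is symmetric and contains $1$. There is a constant $C$ such that every $1$-Lipschitz map from any $X_n$ to a Hilbert space has variance at most $C$. Take the weight $c$ from Proposition~\ref{pro:wandering}.

Fix $n$ and $z\in Z$, and write $\phi=\phi_n$. Define $y=(z,v_1,v_2,\dots)\in\bY$ recursively, by letting $v_i$ be the mean of the map
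\[ X_n\to\cU,\qquad x\mapsto\phi(x)f_i(\phi(x)^{-1}y). \]
This map involves only $z,v_1,\dots,v_{i-1}$, and it is $\delta_i(S)$-Lipschitz. Summing the variance bounds with the weights $c_i$ gives
\[ \frac1{|X_n|}\sum_{x\in X_n}r_c(\phi(x)^{-1}y)^2\le C\cost_S(c). \]
Put $R^2=2C\cost_S(c)$. Then $\phi(x)^{-1}y\in\bY_c(R)$ for at least half of the vertices $x$. Since $\bY_c(R)$ is wandering, the number of values of $\phi$ on these vertices is bounded independently of $n$. This contradicts the condition on the fibers of $\phi_n$.
\end{proof}

\end{document}
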